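\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{THEOREM}[section]
\newtheorem{cor}[thm]{COROLLARY}
\newtheorem{defn}[thm]{DEFINITION}
\newtheorem{ex}[thm]{EXAMPLE}
\newtheorem{lemma}[thm]{LEMMA}
\newtheorem{prob}[thm]{PROBLEM}
\newtheorem{prop}[thm]{PROPOSITION}

\newcommand{\cM}{{\mathcal M}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\e}{{\varepsilon}}
\newcommand{\Fix}{{\rm Fix}}
\newcommand{\fX}{{\mathfrak{X}}}
\newcommand{\mN}{{\mathbb N}}
\newcommand{\mZ}{{\mathbb Z}}
\newcommand{\G}{\Gamma}

\begin{document}

\title{Orbit equivalence for Cantor actions with Noetherian isotropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every minimal action of a virtually polycyclic group on a Cantor space is topologically orbit equivalent to an action of the integers. No form of freeness is assumed.
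More generally, this holds for the minimal actions of virtually solvable groups of finite Pr\"ufer rank whose isotropy groups are Noetherian.
As an application, these actions are classified by their invariant measures.
The proof is by Noetherian induction on isotropy groups, which also shows that the orbit relation of every Cantor action of a virtually polycyclic group, minimal or not, embeds continuously in $E_0$.
\end{abstract}

\maketitle

\section{Introduction and main results}\label{sec-intro}

In 1995, Giordano, Putnam and Skau \cite{GPS1995} classified the minimal homeomorphisms of a Cantor space up to orbit equivalence. Their later work with Matui \cite{GMPS2008,GMPS2010} extended the classification to minimal actions of finitely generated abelian groups, by showing that each such action has the orbits of a single homeomorphism.

A minimal action of an abelian group is free, once its kernel is factored out. This fails already for the infinite dihedral group, and for the Heisenberg group there can be infinitely many Cantor sets of points with infinite isotropy. Hurder and Lukina \cite[Section~3]{HL2020} discovered that the ascending chain condition controls such behavior: a minimal equicontinuous action is locally quasi-analytic unless its isotropy groups contain infinite ascending chains of subgroups. They used this to classify nil-solenoids. Here we turn their chain condition into a method of induction over the fixed-point sets of an arbitrary action, and apply it to the orbit equivalence problem. We begin by fixing terminology.

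All groups are countable. A \emph{Stone space} is a compact, metrizable, totally disconnected space. An action by homeomorphisms is denoted by $(\fX,G,\Phi)$, with $gx = \Phi(g)(x)$, and is a \emph{Cantor action} if $\fX$ is a Cantor space. Its \emph{orbit relation} is $R_\Phi = \{(x,gx) \mid x \in \fX, ~ g \in G\}$. An equivalence relation is \emph{minimal} if its classes are dense. Two relations $R$ and $R'$ are \emph{orbit equivalent} if $(h \times h)(R) = R'$ for some homeomorphism $h$. No continuity is required of the orbit cocycles. We write $\cM(R)$ for the set of $R$-invariant Borel probability measures.

The following is the topological form of Weiss's question on hyperfiniteness, as stated for example by Schneider and Seward in \cite[Section~1]{SS2024}.

\begin{prob}\label{prob-main}
Is every minimal Cantor action of a given amenable group $G$ orbit equivalent to an action of $\mZ$?
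\end{prob}

The strongest published answer known to us is that of \cite{GMPS2010}, for finitely generated abelian groups. The case of nilpotent groups is explicitly left open in \cite{SS2024}.

A group is \emph{Noetherian} if every ascending chain of its subgroups stabilizes. Virtually polycyclic groups have this property. A group has \emph{finite rank} (in the sense of Pr\"ufer) if there is a uniform bound on the number of generators needed for its finitely generated subgroups. The class of virtually solvable groups of finite rank contains the virtually polycyclic groups, and is closed under subgroups and quotients.

\begin{defn}\label{def-NI}
An action $(\fX,G,\Phi)$ has \emph{Noetherian isotropy} if the group $G_x = \{g \in G \mid gx = x\}$ is Noetherian for every $x \in \fX$.
\end{defn}

\begin{thm}\label{thm-main1}
Let $G$ be a virtually solvable group of finite rank. Then every minimal Cantor action of $G$ with Noetherian isotropy is orbit equivalent to a minimal action of $\mZ$.
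\end{thm}

The hypothesis on isotropy is automatic when $G$ is Noetherian, so Problem~\ref{prob-main} is settled for the following groups.

\begin{cor}\label{cor-main1}
Every minimal Cantor action of a virtually polycyclic group, and in particular of a finitely generated nilpotent group, is orbit equivalent to a minimal action of $\mZ$.
\end{cor}

Example~\ref{ex-BS} obtains the same conclusion for all minimal Cantor actions of the Baumslag--Solitar groups $BS(1,n)$. Together with \cite{GPS1995}, we get a complete invariant.

\begin{cor}\label{cor-main2}
Two actions as in Theorem~\ref{thm-main1}, possibly of different groups, are orbit equivalent if and only if some homeomorphism carries the invariant probability measures of the first onto those of the second.
\end{cor}

Our second main result does not require minimality. Let $E_0$ be the relation of eventual equality on $\{0,1\}^{\mN}$. A relation $Q$ on a Stone space $Z$ \emph{embeds continuously in $E_0$} if there is a continuous injection $c \colon Z \to \{0,1\}^{\mN}$ with $Q = (c \times c)^{-1}(E_0)$.

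\begin{thm}\label{thm-main2}
Let a virtually solvable group of finite rank act on a Stone space with Noetherian isotropy. Then the orbit relation embeds continuously in $E_0$. In particular, this holds for every action of a virtually polycyclic group on a Stone space.
\end{thm}

Such embeddings were constructed for actions of $\mZ^d$ by Gao and Jackson \cite{GJ2015}, and for free actions of locally nilpotent groups in \cite[Theorem~1.2]{SS2024}. Conley, Jackson, Marks, Seward and Tucker-Drob \cite{CJMST2023} proved that all Borel actions of polycyclic groups are hyperfinite, and their results on free actions are an essential input for us. In the Borel category, one can separate the points according to the conjugacy class of their isotropy group and treat each piece by itself. These pieces can be dense, so the same approach does not yield a continuous map.

Section~\ref{sec-af} gives an absorption theorem, which reduces Theorem~\ref{thm-main1} to finding an embedding in $E_0$ and a family of F{\o}lner partitions. Section~\ref{sec-noetherian} sets up the induction. It is carried out in Section~\ref{sec-embed} to construct the embedding, and in Section~\ref{sec-class} to construct the partitions. Appendix~\ref{sec-examples} gives examples. We do not settle Problem~\ref{prob-main} for general amenable groups.

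\section{AF relations and absorption}\label{sec-af}

In this section, we prove a criterion for orbit equivalence to a $\mZ$-action. For an equivalence relation $R$, we write $R[x]$ for the class of $x$, $R[Y]$ for the saturation of a set $Y$, and $R|Y = R \cap (Y \times Y)$. The equivalence relation generated by $R$ and $Q$ is $R \vee Q$.

A relation $K$ on a Cantor space $\fX$ is \emph{elementary} if there is a finite clopen partition of $\fX$ into \emph{levels} $C_{v,i}$, with homeomorphisms $\tau_{v,i} \colon C_{v,1} \to C_{v,i}$ and $\tau_{v,1} = id$, such that the classes of $K$ are the sets $\{\tau_{v,i}(x)\}_i$ for $x \in C_{v,1}$. The levels with a given $v$ form a \emph{tower}. If $K' \subset K$ is also elementary, then $\{x \mid (\tau_{v,i}x,\tau_{v,j}x) \in K'\}$ is clopen. So after subdividing the towers of $K$, the relation $K'$ has the same pattern on all the classes in a tower.

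An \emph{AF relation} is an increasing union $T = \bigcup K_n$ of elementary relations. A closed set is \emph{$T$-thin} if it is null for all $\mu \in \cM(T)$. It is \emph{$T$-sparse} if it meets each class at most once. We use the following known results.

\begin{thm}\label{thm-known}
Let $T$ and $T'$ be minimal AF relations on Cantor spaces.
\begin{enumerate}
\item \cite{GPS1995,GPS2004} The relation $T$ is orbit equivalent to the tail relation on the path space of a simple Bratteli diagram, and to a minimal $\mZ$-action. Every minimal Cantor $\mZ$-action is orbit equivalent to a minimal AF relation.
\item \cite[Theorem~2.3]{GPS1995} The relations $T$ and $T'$ are orbit equivalent if and only if some homeomorphism carries $\cM(T)$ onto $\cM(T')$.
\item \cite[Lemma~4.15]{GPS2004}, \cite{MR2023} Every homeomorphism between two closed $T$-sparse sets extends to a homeomorphism $h$ with $(h \times h)(T) = T$.
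\end{enumerate}
\end{thm}

Let $T = \bigcup K_n$ be AF. Weak limits of uniform measures on $K_n$-classes, as $n \to \infty$, lie in $\cM(T)$. Hence, for a continuous real function $f$,
\begin{equation}\label{eq-average}
\limsup_{n \to \infty} \ \max_{x \in \fX} \ \frac{1}{|K_n[x]|} \sum_{y \in K_n[x]} f(y) ~ \leq ~ \max_{\mu \in \cM(T)} \int f \, d\mu \ .
\end{equation}
If $Y$ is $T$-thin, then by Dini's theorem its small clopen neighborhoods $W$ have uniformly small measure. By \eqref{eq-average}, such a $W$ contains a small fraction of each $K_n$-class for $n$ large. If $T$ is minimal and $U$ is a non-empty open set, then $K_n[U] = \fX$ for $n$ large, by compactness.

The next result is an analog of the splitting theorem of Matui \cite{Matui2008}, with no \'etale condition on $Y$.

\begin{prop}\label{prop-split}
Let $T$ be a minimal AF relation and let $Y$ be $T$-thin. Then there is a minimal AF relation $S \subset T$ such that $Y$ is $S$-sparse, $T = S \vee (T|Y)$, and $\cM(S) = \cM(T)$.
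\end{prop}
\proof
Write $T = \bigcup K_n$ with $K_0$ the diagonal. Passing to a subsequence of the $K_n$ as we go, we construct clopen sets $\fX = W_0 \supset W_1 \supset \cdots$ with intersection $Y$, and increasing elementary relations $S_n \subset K_n$, with $S_0 = K_0$, such that:
\begin{itemize}
\item[(a)] Distinct points of $W_n$ are not $S_n$-equivalent.
\item[(b)] Let $D$ be a $K_j$-class with $j \leq n$. If $D$ misses $W_n$, then $D$ lies in one $S_n$-class. Otherwise, each point of $D$ is $S_n$-equivalent to a point of $D \cap W_n$.
\item[(c)] For $n \geq 1$, each $S_n$-class is a union of $K_{n-1}$-classes, except for a fraction at most $1/n$ of its points.
\end{itemize}
Assume that stage $n$ is complete, and let $N$ bound the size of the $K_n$-classes. Choose a neighborhood $W_{n+1} \subset W_n$ of $Y$, as small as we like, and then $K_{n+1}$, so that every $K_{n+1}$-class $C$ satisfies
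$$ N \, ((n+1)N+1) \ |C \cap W_{n+1}| ~ \leq ~ |C| \ . $$
We define $S_{n+1}$ on one class $C$ in each tower, and copy it to the other classes in that tower. Here the towers are subdivided so that $W_n$, $W_{n+1}$, $S_n$ and $K_0, \ldots, K_n$ have a constant pattern on each.

If $C$ misses $W_{n+1}$, it is a single $S_{n+1}$-class. Otherwise, the $S_{n+1}$-classes in $C$ are the fibers of a map $p \colon C \to C \cap W_{n+1}$, defined as follows. Call a $K_n$-class in $C$ \emph{vacant} if it misses $W_{n+1}$. There are at least $(n+1)N|C \cap W_{n+1}|$ vacant classes. Let $p$ be constant on each of them, and let it take each value on at least $(n+1)N$ of them. If $K_n[x]$ is not vacant, then by (a) and (b) there is a unique $a \in W_n \cap S_n[x]$. Take the least $i$ such that $K_i[a]$ meets $W_{n+1}$, and let $p(x)$ be the first point of $K_i[a] \cap W_{n+1}$ for a fixed ordering of $C$.

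The map $p$ is constant on $S_n$-classes and fixes $C \cap W_{n+1}$, which gives $S_n \subset S_{n+1}$ and (a). The fiber over $w$ consists of at least $(n+1)N$ vacant classes and a subset of $K_n[w]$, which gives (c). Condition (b) is clear if $D = C$, if $D$ lies in a vacant class, or if $D$ misses $W_n$. In the remaining case, $a \in D$ for all $x \in D$. If $D$ meets $W_{n+1}$, then $i \leq j$ and so $p(x) \in D$. If not, then $i > j$ and $K_i[a]$ is the same for all $x \in D$, so $p$ is constant on $D$.

Set $S = \bigcup S_n$. By (a), $Y$ is $S$-sparse. For each $K_j$-class $D$ we have $D \cap W_n = D \cap Y$ for $n$ large, so (b) gives $T = S \vee (T|Y)$. By (c), each $S$-class contains a $K_n$-class for every $n$, so $S$ is minimal. Finally, let $\mu \in \cM(S)$. Averaging a continuous $f$ over $S_n$-classes, and using (c) and \eqref{eq-average}, gives $\int f \, d\mu \leq \max_{\nu \in \cM(T)} \int f \, d\nu$. As $\cM(T)$ is compact and convex, $\mu \in \cM(T)$.
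\endproof

It is convenient to allow larger alphabets in embeddings. A \emph{code} on a Stone space $Z$ is a continuous injection $c \colon Z \to \Sigma^{\mN}$, where $\Sigma$ is a countable discrete set. We write $\approx$ for eventual equality of sequences. Each coordinate of a code takes finitely many values, which can be replaced by binary blocks of equal length. Thus $Q$ embeds continuously in $E_0$ if and only if $Q = \{(x,y) \mid c(x) \approx c(y)\}$ for some code $c$.

The absorption theorem of \cite[Theorem~3.2]{Matui2008} assumes that $T|Y$ is \'etale and is open in an AF relation $Q$. The following version has neither hypothesis. The idea of working with sparse sets comes from Melleray and Robert \cite{MR2023}.

\begin{thm}\label{thm-absorb}
Let $T$ be a minimal AF relation, let $Y$ be $T$-thin, and let $Q \supset T|Y$ be an equivalence relation on $Y$ which embeds continuously in $E_0$. Then $T \vee Q$ is orbit equivalent to $T$.
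\end{thm}
\proof
Let $c \colon Y \to \prod_{n \geq 1} \Sigma_n$ be a code for $Q$, with each $\Sigma_n$ finite. Represent $T$ by a simple Bratteli diagram. After telescoping, there are vertices $v_n$ at level $n$ with at least $2|\Sigma_n|$ edges from $v_{n-1}$ to $v_n$. Identify $\Sigma_n$ with a set of these edges. Then $c$ is a homeomorphism of $Y$ onto a closed set $Y' \subset \fX$, and it carries $Q$ onto $T|Y'$. The set $Y'$ uses a fraction at most $2^{-n}$ of the paths from the root to $v_n$, so it is $T$-thin.

Apply Proposition~\ref{prop-split} to $Y$ and to $Y'$, obtaining $S$ and $S'$. Then $T \vee Q = S \vee Q$ and $T = S' \vee (T|Y')$. As $\cM(S) = \cM(S')$, Theorem~\ref{thm-known}(2) gives a homeomorphism $h_1$ carrying $S$ onto $S'$. Both $h_1(Y)$ and $Y'$ are $S'$-sparse. By Theorem~\ref{thm-known}(3), the map $c \circ h_1^{-1} \colon h_1(Y) \to Y'$ extends to a homeomorphism $h_2$ preserving $S'$. Then $h_2 \circ h_1$ carries $S \vee Q$ onto $S' \vee (T|Y') = T$.
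\endproof

The next definition is a variant of almost finiteness \cite{Kerr2020}.

\begin{defn}\label{def-folner}
A Cantor action $(\fX,G,\Phi)$ \emph{has F{\o}lner partitions} if, for each finite $B \subset G$ and $\e > 0$, there are an elementary relation $K$ whose maps $\tau_{v,i}$ are restrictions of elements of $G$, and a clopen set $\partial$, such that $Bx \subset K[x]$ for all $x \notin \partial$, and $|\partial \cap C| \leq \e |C|$ for every $K$-class $C$.
\end{defn}

\begin{thm}\label{thm-criterion}
A minimal Cantor action with F{\o}lner partitions is orbit equivalent to a $\mZ$-action if and only if its orbit relation $R$ embeds continuously in $E_0$.
\end{thm}
\proof
The condition is necessary by Theorem~\ref{thm-known}(1). For the converse, let $B_n$ be increasing finite symmetric sets which contain $e$ and exhaust $G$. We construct increasing elementary relations $T_n$, with $T_0$ the diagonal, finite symmetric sets $D_n \ni e$ with $T_n[x] \subset D_n x$ for all $x$, and clopen sets $\partial_n$ for $n \geq 1$, such that
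\begin{equation}\label{eq-nested}
B_n x \subset T_n[x] ~ \text{ for } x \notin \partial_n \ , \qquad |\partial_n \cap T_n[x]| \leq |T_n[x]|/n ~ \text{ for all } x \ .
\end{equation}

Given $T_n$, let $\sigma(x)$ be the point of $T_n[x]$ in the first level of its tower. Take $K$ and $\partial_{n+1} = \partial$ from Definition~\ref{def-folner}, for $B = D_n B_{n+1}$ and $\e$ small. Let $T_{n+1} = \{(x,y) \mid (\sigma x, \sigma y) \in K\}$. This relation is elementary, it contains $T_n$, and it has a suitable set $D_{n+1}$. For $x \notin \partial$ we have $\sigma(B_{n+1}x) \subset K[x]$, which gives the first condition.

A class of $T_{n+1}$ has the form $C' = \sigma^{-1}(C)$ for a $K$-class $C$, and it contains $C - \partial$. If $x \in C' - C$, then $\sigma(x) \in C \cap \partial$. So $|C'| \geq (1-\e)|C|$ and $|C' \cap \partial| \leq (1 + |D_n|)\, \e \, |C|$, which gives the second condition.

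Let $T = \bigcup T_n \subset R$. For $n \geq 2$, each $T_n$-class contains a set $B_n x$, so $T$ is minimal. The closed sets $Y_m = \bigcap_{n \geq m} \partial_n$ are $T$-thin by \eqref{eq-nested}. If $g \in B_m$ and $(x,gx) \notin T$, then both $x$ and $gx$ lie in $Y_m$. Choose clopen sets $U_m$ decreasing to a point $x_0$, and $n_m$ such that $T_{n_m}[U_m] = \fX$. The set
$$ Y = \{x_0\} \cup \bigcup_{m \geq 1} \left( U_m \cap T_{n_m}[Y_m] \right) $$
is closed and $T$-thin, and $Y_m \subset T[Y]$ for all $m$. Hence $R = T \vee (R|Y)$. Now apply Theorem~\ref{thm-absorb} with $Q = R|Y$, followed by Theorem~\ref{thm-known}(1).
\endproof

\section{Actions with Noetherian isotropy}\label{sec-noetherian}

In this section, we describe the stratification on which the inductions take place. Let $(\fX,G,\Phi)$ be an action on a Stone space with Noetherian isotropy. Let $\cS$ be the set of subgroups $H \subset G$ whose fixed-point set $\Fix(H)$ is non-empty. For $H \in \cS$, let $N_H$ be its normalizer, and set
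$$ \G_H = N_H/H \ , \qquad F_H = \{x \in \fX \mid G_x = H\} \ . $$
The group $\G_H$ acts on $\Fix(H)$, and it acts freely on the invariant subset $F_H$. The complement of $F_H$ is a countable union of closed sets,
\begin{equation}\label{eq-strata}
\Fix(H) - F_H = \bigcup_{g \notin H} \Fix(\langle H, g \rangle) \ .
\end{equation}

\begin{lemma}\label{lem-acc}
The set $\cS$ is countable, and every ascending chain in $\cS$ stabilizes. If $H \in \cS$ and $H \subset gHg^{-1}$, then $g \in N_H$. In particular, if $x \in F_H$ and $gx \in \Fix(H)$, then $g \in N_H$.
\end{lemma}
\proof
The members of $\cS$ are finitely generated, so there are countably many. By compactness, the groups in an ascending chain have a common fixed point $x$, so the chain lies in $G_x$ and stabilizes. Applying this to the chain $g^n H g^{-n}$ gives the second claim. For the last one, note that $G_{gx} = gHg^{-1}$.
\endproof

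An action is \emph{topologically free} if $\Fix(g)$ has empty interior for all $g \ne e$. The following is the local quasi-analyticity theorem of \cite{HL2020}, in a form which does not assume equicontinuity.

\begin{prop}\label{prop-LQA}
Suppose that the action is minimal. Then there are $H \in \cS$ and a clopen set $U \subset \Fix(H)$ whose distinct translates partition $\fX$, and whose stabilizer is $N_H$. The action of $\G_H$ on $U$ is minimal and topologically free, and has Noetherian isotropy.
\end{prop}
\proof
Let $H$ be maximal among the subgroups for which the interior $U$ of $\Fix(H)$ is non-empty. Then $N_H$ preserves $U$. If $gU$ meets $U$, then $\langle H, g^{-1}Hg \rangle$ fixes an open set pointwise. So $g^{-1}Hg \subset H$ by maximality, and $g \in N_H$ by Lemma~\ref{lem-acc}. Thus the translates of $U$ are equal or disjoint. They cover $\fX$, so they are finite in number and clopen, and $\G_H$ is minimal on $U$. Its isotropy groups are the groups $G_x/H$. By maximality again, an element which fixes a non-empty open subset of $U$ pointwise lies in $H$.
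\endproof

The strata $F_H$ need not be locally compact, so we have to adapt the results on free actions from \cite{CJMST2023}. For a finite symmetric set $B \subset \G$ and a subset $V$ of a $\G$-space, the \emph{$B$-components} of $V$ are the connected components of the graph on $V$ with edges $(x,bx)$, for $b \in B$.

\begin{prop}\label{prop-free}
Let $\G$ be virtually solvable of finite rank, acting freely on a subspace $F$ of a Stone space.
\begin{enumerate}
\item There is $d \geq 0$ such that, for each finite symmetric $B \subset \G$, there are a finite $D \subset \G$ and a clopen partition $V_0, \ldots, V_d$ of $F$ for which the $B$-component of each $x \in V_i$ in $V_i$ is contained in $Dx$.
\item For each finite $B \subset \G$ and $\delta > 0$, there are finitely many non-empty finite sets $S_j \subset \G$ and clopen sets $V_j \subset F$ such that the sets $sV_j$, for $s \in S_j$, partition $F$, and $|\{s \in S_j \mid Bs \not\subset S_j\}| \leq \delta |S_j|$.
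\end{enumerate}
\end{prop}
\proof
For $F$ compact, these are \cite[Theorems~1.3 and~1.4]{CJMST2023}, which apply to $\G$ by \cite[Lemma~2.1]{CJMST2023}. Statement (1) is then the finiteness of the dynamic asymptotic dimension. Both statements pull back under continuous equivariant maps, so it suffices to map $F$ to a free action on a Stone space.

For $g \ne e$, partition $F$ into countably many clopen sets $A_j$ with $gA_j \cap A_j = \emptyset$. Coloring these sets in turn, give $x \in A_j$ the least color not yet used at $g^{\pm 1}x$. This defines a continuous map $\kappa_g \colon F \to \{0,1,2\}$ with $\kappa_g(gx) \ne \kappa_g(x)$. The map $x \mapsto (\kappa_g(hx))_{g \ne e, \, h \in \G}$ is equivariant for the shift $(\gamma \omega)(g,h) = \omega(g,h\gamma)$. Each $\omega$ in the closure of its image has $\omega(g,g) \ne \omega(g,e)$, so the action on this closure is free.
\endproof

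We use two elementary facts about a Stone space $Z$. First, an embedding in $\{0,1\}^{\mN}$ orders $Z$ lexicographically, and the order of finitely many distinct points is unchanged by small perturbations. Second, a locally constant map on a subspace $F$ extends, with the same range, to a locally constant map on an open neighborhood of $F$. Indeed, $F$ is covered by countably many disjoint clopen subsets of $Z$, on each of which the map takes one value.

\section{Continuous embeddings and Noetherian induction}\label{sec-embed}

In this section, we prove Theorem~\ref{thm-main2}. We start with a single stratum. A \emph{move} of a $\G$-space is a map $x \mapsto \theta(x)x$, where $\theta$ is a locally constant map to $\G$ with finite range. The first lemma is a continuous counterpart of the theorem in \cite{CJMST2023} that finite Borel asymptotic dimension implies hyperfiniteness.

\begin{lemma}\label{lem-centers}
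Let $\G$ and $F$ be as in Proposition~\ref{prop-free}. There are moves $\alpha_k$ of $F$, with $\alpha_0 = id$, such that for all $x \in F$ and $g \in \G$ we have $\alpha_k(gx) = \alpha_k(x)$ for all large $k$.
\end{lemma}
\proof
First, let $B \ni e$ be finite and symmetric, and take $V_0, \ldots, V_d$ from Proposition~\ref{prop-free}(1) for $B^2$. If $Bx$ meets $V_i$, then it meets exactly one $B^2$-component of $V_i$, and we let $r^i(x)$ be the least point of that component. Otherwise set $r^i(x) = x$. The maps $r^i$ are moves, and for each $x$, one of them is constant on $Bx$.

Let $A_k \ni e$ be increasing finite sets which exhaust $\G$. We define moves $p^0_k, \ldots, p^d_k$ recursively, with $p^i_0 = id$. Let $E \ni e$ be a finite symmetric set containing all group elements used by the $p^i_{k-1}$. Take moves $r^0_k, \ldots, r^d_k$ as above, for a set $B \supset EA_kE^2$. Say that $x$ is \emph{$i$-deep} at stage $k$ if $r^i_k$ is constant on $EA_kE \, p^i_{k-1}(x)$. Every $x$ is $i$-deep for some $i$. Let $i_k(x)$ be the least such index, which is locally constant as the action is free. Set
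$$ p^j_k(x) = r^j_k(p^j_{k-1}(x)) ~ \text{ for } j \leq i_k(x) \ , \qquad p^j_k(x) = p^{i_k(x)}_k(x) ~ \text{ for } j > i_k(x) \ , $$
and let $\alpha_k = p^d_k$.

Let $y = gx$. By symmetry, assume that $i = \liminf i_k(x) \leq \liminf i_k(y)$. Consider only $k$ so large that $g \in A_k$ and $i_k(x), i_k(y) \geq i$. Then $p^i_k = r^i_k \circ p^i_{k-1}$ at both points. At a stage with $i_k(x) = i$ we get $p^i_k(x) = p^i_k(y)$, because $p^i_{k-1}(y) \in EA_kE \, p^i_{k-1}(x)$. This equality then persists. At the next stage with $i_k(x) = i$, the point $y$ is also $i$-deep, so $p^j_k(x) = p^j_k(y)$ for all $j \geq i$. From then on, the recursion for the indices $j \geq i$ is the same at $x$ and $y$.
\endproof

In the next two lemmas, $\Theta$ is a countably infinite alphabet disjoint from $\Sigma$. We use its letters as names for finite pieces of data. The first lemma assembles codes on countably many closed sets.

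\begin{lemma}\label{lem-patch}
Let $Z_1, Z_2, \ldots$ be closed subsets of a Stone space $Z$, with codes $c_i \colon Z_i \to \Sigma^{\mN}$. There is a code $c \colon Z \to (\Sigma \cup \Theta)^{\mN}$ such that each $x \in \bigcup Z_i$ satisfies $c(x) \approx c_i(x)$ for some $i$ with $x \in Z_i$.
\end{lemma}
\proof
If all $Z_i$ are empty, take any code with letters in $\Theta$. Otherwise, extend each $c_i$ to a continuous map on $Z$, and choose clopen sets $Z_{i,n}$ decreasing to $Z_i$. Let $i_n(x)$ be the least $i \leq n$ with $x \in Z_{i,n}$, or $n+1$ if there is none. Choose finite clopen partitions $\cP_n$ with mesh tending to $0$, such that $i_n$ and the letters $0, \ldots, n$ of $c_1, \ldots, c_{n+1}$ are constant on each cell of $\cP_n$. If $n = 0$ or $i_n(x) \ne i_{n-1}(x)$, let $c(x)(n) \in \Theta$ name the cell of $x$ in $\cP_n$. Otherwise, let $c(x)(n) = c_{i_n(x)}(x)(n)$.

The map $c$ is continuous. For $x \in \bigcup Z_i$, the index $i_n(x)$ is eventually the least $i$ with $x \in Z_i$, which gives the stated property. Suppose that $c(x) = c(y)$. If this sequence has infinitely many letters from $\Theta$, then $x = y$. Otherwise, the last such letter determines an index $i$ with $x, y \in Z_i$. Together with the later letters, it shows that $c_i(x) = c_i(y)$, so again $x = y$.
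\endproof

The second lemma adds one stratum. On the free part, it uses the coding of Gao and Jackson \cite{GJ2015}, as presented in \cite[Section~3]{SS2024}. Near the higher strata, the next step of that coding may not be decidable at the current precision. The code then waits, and meanwhile copies the code of the higher strata. The waiting times must be eventually constant along orbits.

\begin{lemma}\label{lem-extend}
Let $\G$ be virtually solvable of finite rank, acting on a Stone space $Z$. Let $F \subset Z$ be an invariant $G_\delta$ set on which the action is free, and let $\tilde{c} \colon Z \to \Sigma^{\mN}$ be a code. Then there is a code $c \colon Z \to (\Sigma \cup \Theta)^{\mN}$ such that:
\begin{enumerate}
\item if $x \notin F$, then $c(x) \approx \tilde{c}(gx)$ for some $g \in \G$;
\item if $x \in F$, then $c(x)$ has infinitely many letters from $\Theta$;
\item if $x, y \in F$, then $c(x) \approx c(y)$ if and only if $y \in \G x$.
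\end{enumerate}
\end{lemma}
\proof
Let $\alpha_k(x) = \theta_k(x)x$ be the moves of Lemma~\ref{lem-centers}, with $\theta_0 = e$. Choose open sets $Z = O_0 \supset O_1 \supset \cdots$ with intersection $F$, such that $\theta_k$ extends to a locally constant map on $O_k$. Choose increasing finite symmetric sets $D_k \ni e$ which contain the range of $\theta_k$. As $O_k$ is a countable union of clopen sets, there is a continuous map $s_k \colon Z \to \mN \cup \{\infty\}$ which is finite exactly on $O_k$. Define $\tau_0 = 0$ and
$$ \tau_k(z) = \max_{g \in D_k^2} \ \max \{ s_k(gz), \ \tau_{k-1}(gz) + 1 \} \ . $$
These maps are continuous, and are finite on $F$. Set
$$ t_k(x) = \tau_k(\alpha_k(x)) ~ \text{ for } x \in O_k \ , \qquad t_k(x) = \infty ~ \text{ otherwise.} $$
For $k \geq 1$ and $x \in O_k$, both $x$ and $\alpha_{k-1}(x)$ lie in $D_k^2 \, \alpha_k(x)$. Hence $t_k \geq s_k$ and $t_k \geq t_{k-1} + 1$. It follows that the sets $\{t_k = n\}$ are clopen, and that $x \in F$ exactly when all $t_k(x)$ are finite.

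Fix a metric on $Z$. Choose finite clopen partitions $\cP_n$ such that, for each cell $P \in \cP_n$, the letters $0, \ldots, n$ of $\tilde{c}$ are constant on $P$, and $gP$ has diameter at most $1/(n+1)$ for all $g \in D_n^2$. Set $h_0 = e$ and $h_k(x) = \theta_k(x)\theta_{k-1}(x)^{-1}$. Define $c$ as follows.
\begin{itemize}
\item If $n = t_k(x)$, then $c(x)(n) \in \Theta$ names $k$, the element $h_k(x)$, and the cell of $\alpha_k(x)$ in $\cP_n$.
\item If $t_k(x) < n < t_{k+1}(x)$, then $c(x)(n) = \tilde{c}(\alpha_k(x))(n)$.
\end{itemize}
This map is continuous, and it satisfies (1) and (2).

Let $x, y \in F$ lie in one orbit. Then $\alpha_k(x) = \alpha_k(y)$ for large $k$. It follows that $t_k(x) = t_k(y)$, and by freeness that $h_k(x) = h_k(y)$, for large $k$. Thus $c(x) \approx c(y)$.

Conversely, let $x, y \in F$, and suppose that $c(x)$ and $c(y)$ agree from the position $t_m(x)$ on. For $k > m$, the element $w = h_k \cdots h_{m+1} \in D_k^2$ is the same for both points. Moreover, $w \alpha_m(x)$ and $w \alpha_m(y)$ lie in one cell of $\cP_n$, where $n = t_k(x) \geq k$. So $\alpha_m(x)$ and $\alpha_m(y)$ are at distance at most $1/(k+1)$ for all $k > m$, and hence are equal. This proves (3). The case $m = 0$ shows that $c$ is injective on $F$.

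Finally, for $x \notin F$, the sequence $c(x)$ has finitely many letters from $\Theta$. It determines the last $k$ with $t_k(x)$ finite, the element $\theta_k(x) = h_k \cdots h_0$, and the whole sequence $\tilde{c}(\alpha_k(x))$. So it determines $x$, and $c$ is a code.
\endproof

\proof[Proof of Theorem~\ref{thm-main2}]
Let $\cS_0 \subset \cS$ contain one group from each conjugacy class. For $H, L \in \cS_0$, write $H \prec L$ if $H$ is properly contained in a conjugate of $L$. By Lemma~\ref{lem-acc}, this is a strict partial order with no infinite ascending chains. Choose pairwise disjoint countably infinite alphabets $\Theta_H$ and $\Theta'_H$, for $H \in \cS_0$.

By Noetherian recursion, we define codes $c_H$ on $\Fix(H)$, using only letters from $\Theta_L \cup \Theta'_L$ with $H \preceq L$. Assume that $c_L$ is defined for all $L \succ H$. Each non-empty set in the union \eqref{eq-strata} has the form $\gamma \Fix(L)$ with $L \succ H$, and so carries the code $c_L \circ \gamma^{-1}$. Lemma~\ref{lem-patch}, with the alphabet $\Theta'_H$, assembles these into a code $\tilde{c}$ on $\Fix(H)$. Then Lemma~\ref{lem-extend}, applied to $\G_H$, $F_H$, $\tilde{c}$ and $\Theta_H$, gives $c_H$.

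By induction and Lemma~\ref{lem-extend}(1), for each $x \in \Fix(H)$ there are $L \in \cS_0$ and $x' \in F_L \cap Gx$ with $c_H(x) \approx c_L(x')$.

Let $c = c_{\{e\}}$, which is a code on $\fX$. Given $x, y \in \fX$, take $x' \in F_L \cap Gx$ and $y' \in F_M \cap Gy$ with $c(x) \approx c_L(x')$ and $c(y) \approx c_M(y')$. If $y \in Gx$, then $L = M$ and $y' \in N_L x'$, so $c(x) \approx c(y)$ by Lemma~\ref{lem-extend}(3). Conversely, suppose that $c(x) \approx c(y)$. By Lemma~\ref{lem-extend}(2), letters from $\Theta_L$ occur in $c_M(y')$, so $M \preceq L$. By symmetry $L = M$, and Lemma~\ref{lem-extend}(3) gives $y \in Gx$.
\endproof

\section{Fixed-point sets and classification}\label{sec-class}

In this section, we construct F{\o}lner partitions and prove Theorem~\ref{thm-main1}. Until the final proof, $(\fX,G,\Phi)$ is a minimal, topologically free Cantor action with Noetherian isotropy, and $G$ is virtually solvable of finite rank.

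Call a closed set $Z \subset \fX$ \emph{negligible} if, for every non-empty clopen set $U$, there is a locally constant map $\theta \colon Z \to G$ such that $z \mapsto \theta(z)z$ is an injection of $Z$ into $U$. By compactness, such an injection extends to a clopen neighborhood of $Z$.

A closed set which is covered by countably many negligible sets $Z_k$ is negligible. To see this, inject neighborhoods of the $Z_k$ into disjoint clopen subsets of $U$, and pass to a finite subcover.

The proof of the next result combines Noetherian induction with a matching argument of the kind used by Kerr \cite{Kerr2020} to deduce comparison from finite dimension.

\begin{prop}\label{prop-negligible}
For every non-trivial subgroup $H \subset G$, the set $\Fix(H)$ is negligible.
\end{prop}
\proof
Suppose not. By Lemma~\ref{lem-acc}, there is a maximal non-trivial $H$ for which $Z = \Fix(H)$ is not negligible. Write $N = N_H$ and $F = F_H$. By \eqref{eq-strata}, every closed subset of $Z - F$ is negligible. The group $N$ has infinite index in $G$. Otherwise, the finitely many translates of $Z$ would form a closed invariant set and so cover $\fX$, and $Z$ would have interior.

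Let $d$ be given by Proposition~\ref{prop-free}(1) for the action of $\G_H$ on $F$. Let $U$ be a non-empty clopen set, and choose disjoint non-empty clopen sets $U_0, \ldots, U_{d+1} \subset U$. By minimality, there is a finite $A \subset G$ such that $Ax$ meets each $U_i$, for all $x \in \fX$. Let $m = |A|$, and choose $g_1, \ldots, g_m$ in distinct left cosets of $N$. The sets $g_jF$ are disjoint, as their points have different isotropy groups. Set $E = \bigcup_j Ag_j$.

For a finite set $C \subset F$, the $m|C|$ points $g_jz$ with $z \in C$ are distinct. Each is carried into $U_i$ by an element of $A$, and at most $m$ of them go to the same point. So $|EC \cap U_i| \geq |C|$. By Hall's marriage theorem, for every finite $C \subset F$ and every $i$,
\begin{equation}\label{eq-hall}
\text{there is } \theta \colon C \to E \text{ such that } z \mapsto \theta(z)z \text{ injects } C \text{ into } U_i \ .
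\end{equation}

Let $B$ be the image of $E^{-1}E \cap N$ in $\G_H$, and let $V_0, \ldots, V_d$ be the corresponding partition of $F$. On each $B$-component $C$ of $V_i$, choose $\theta$ as in \eqref{eq-hall}. The choices can be made locally constant. Indeed, write $C = Sz_0$, where $z_0$ is the least point of $C$ and $S \subset \G_H$. Condition \eqref{eq-hall} involves only the set $S$, the list of pairs $(a,s) \in E \times S$ with $asz_0 \in U_i$, and the coincidences among the points $asz_0$. The first two are locally constant in $z_0$, and the coincidences are determined by $G_{z_0} = H$. We choose $\theta$ as a function of these data.

The map $\iota(z) = \theta(z)z$ is injective on $F$. For if $\iota(z) = \iota(z')$, then $z$ and $z'$ lie in the same $V_i$, and $z' = gz$ with $g \in E^{-1}E$. By Lemma~\ref{lem-acc} we have $g \in N$. So $z$ and $z'$ lie in the same $B$-component, and thus $z = z'$.

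Extend $\theta$, and with it $\iota$, to a relatively open set $O \subset Z$ containing $F$. Let $O'$ be the set of $z \in O$ such that $\iota(z) \in U_0 \cup \cdots \cup U_d$, and such that for each $g \in E^{-1}E - H$:
\begin{itemize}
\item if $g \notin N$, then $gz \notin Z$;
\item if $g \in N$, then $gz \in O$ and $\iota(gz) \ne \iota(z)$.
\end{itemize}
The set $O'$ is open in $Z$. It contains $F$, by Lemma~\ref{lem-acc} and the previous paragraph. The map $\iota$ is injective on $O'$, since distinct points of $O'$ with the same image would differ by an element of $E^{-1}E - H$.

The closed set $Z - O'$ is negligible, so it has a clopen neighborhood $W$ which injects into $U_{d+1}$. Using this injection on $Z \cap W$, and $\iota$ on $Z - W$, we inject $Z$ into $U$. Thus $Z$ is negligible, which is a contradiction.
\endproof

\begin{prop}\label{prop-folner}
The action $(\fX,G,\Phi)$ has F{\o}lner partitions.
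\end{prop}
\proof
Let $B \subset G$ be finite and let $0 < \e < 1$. The group $G$ is infinite, so we can assume that $|B| \geq 2/\e$. The set $F$ of points with trivial isotropy is dense, by the Baire Category Theorem. Take $S_j$ and non-empty $V_j \subset F$ from Proposition~\ref{prop-free}(2), with $\delta = \e/2$. Each $S_j$ contains a set $Bs$, so $|S_j| \geq 2/\e$.

Let $O_j$ be the interior of the closure of $V_j$ in $\fX$. As $F$ is dense and $V_j$ is clopen in $F$, we have $O_j \cap F = V_j$. So the open sets $sO_j$, for $s \in S_j$, are pairwise disjoint and cover $F$. The complement $Z$ of their union is closed and lies in $\bigcup_{g \ne e} \Fix(g)$. By Proposition~\ref{prop-negligible}, it is negligible.

Fix $s_0 \in S_1$ and a non-empty clopen set $U \subset s_0O_1$. There are a clopen set $W \supset Z$ and an injection $\iota \colon W \to U$ given locally by elements of $G$. The sets $sO_j - W$ form a finite open partition of $\fX - W$, so they are clopen. Let
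$$ C_j = \bigcup_{s \in S_j} s^{-1}(sO_j - W) \ , $$
and enlarge $C_1$ by adding $s_0^{-1}U$. Then $C_j \subset O_j$ is clopen. The disjoint sets $sC_j$ cover $U$ and $\fX - W$, so the complement $W'$ of their union is a clopen subset of $W$.

Let the classes of $K$ be the sets $S_jx$ for $x \in C_j$, with each point $w \in W'$ added to the class of $\iota(w)$. A class meets $U$ at most once, so it receives at most one new point. After subdividing $C_1$, we see that $K$ is elementary, with its maps given by elements of $G$. Let $\partial$ be the union of $W'$ and the sets $sC_j$ with $Bs \not\subset S_j$. Then $Bx \subset K[x]$ for $x \notin \partial$, and a class containing $S_jx$ has at most $\delta|S_j| + 1 \leq \e|S_j|$ points in $\partial$.
\endproof

\proof[Proof of Theorem~\ref{thm-main1}]
Take $H$ and $U$ from Proposition~\ref{prop-LQA}. The orbit relation of $\G_H$ on the Cantor space $U$ is $R_\Phi|U$. This action has F{\o}lner partitions by Proposition~\ref{prop-folner}, and its orbit relation embeds continuously in $E_0$ by Theorem~\ref{thm-main2}. By Theorems~\ref{thm-criterion} and~\ref{thm-known}(1), $R_\Phi|U$ is orbit equivalent to a minimal AF relation $T$.

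Let $\gamma_1U, \ldots, \gamma_kU$ be the distinct translates of $U$. The homeomorphism $(x,i) \mapsto \gamma_ix$ identifies $R_\Phi$ with the product of $R_\Phi|U$ and the full relation on $\{1, \ldots, k\}$. The product of $T$ with this full relation is again minimal and AF, so Theorem~\ref{thm-known}(1) completes the proof.
\endproof

Corollary~\ref{cor-main2} now follows from Theorem~\ref{thm-known}(1) and (2), since an orbit equivalence carries invariant measures onto invariant measures.

\appendix

\section{Examples}\label{sec-examples}

This appendix illustrates the kinds of isotropy which Theorem~\ref{thm-main1} allows.

\begin{ex}[Reflections]\label{ex-dihedral}
{\rm
The infinite dihedral group acts minimally on the Thue--Morse subshift, by the shift and the reversal of sequences. The subshift contains arbitrarily long palindromes of even length, so some reflection has a fixed point. The action is therefore neither free nor equicontinuous.
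}
\end{ex}

\begin{ex}[Heisenberg]\label{ex-heisenberg}
{\rm
The discrete Heisenberg group acts minimally on pairs of $p$-adic integers by
$$ (x,y) \mapsto (x + a, \ y + bx + c) \ , \qquad a,b,c \in \mZ \ . $$
For each rational $p$-adic integer $x_0$, the points of the Cantor set $\{x = x_0\}$ have a common infinite cyclic isotropy group $H$. The group $\G_H \cong \mZ$ acts on this set by translations. These strata are dense, and they fall into infinitely many conjugacy classes.
}
\end{ex}

\begin{ex}[Baumslag--Solitar groups]\label{ex-BS}
{\rm
Let $n \geq 2$ and $G = BS(1,n) = A \rtimes \langle t \rangle$, where $t$ acts on $A = \mZ[1/n]$ as multiplication by $n$. This group is solvable of finite rank, and is not Noetherian. Nevertheless, every minimal Cantor action of $G$ is orbit equivalent to a $\mZ$-action.

If no non-zero element of $A$ has a fixed point, then all isotropy groups are cyclic, and Theorem~\ref{thm-main1} applies. Otherwise, let $0 \ne a \in A$ fix a point $x$. Then $t^{-k}x$ is fixed by $a/n^j$ for all $j \leq k$, so a limit point of this sequence is fixed by the ideal $aA$. This subgroup is normal in $G$, so by minimality it acts trivially. As $A/aA$ is finite, the action factors through a virtually cyclic group, and Corollary~\ref{cor-main1} applies.
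}
\end{ex}

When the isotropy groups contain infinite ascending chains, the recursion in Section~\ref{sec-embed} has no starting point, and our method does not answer the following question.

\begin{prob}
Does Theorem~\ref{thm-main1} hold without the hypothesis of Noetherian isotropy?
\end{prob}

\begin{thebibliography}{10}

\bibitem{CJMST2023}
C.~Conley, S.~Jackson, A.~Marks, B.~Seward and R.~Tucker-Drob,
{\it Borel asymptotic dimension and hyperfinite equivalence relations},
Duke Math. J., 172, 2023; arXiv:2009.06721.

\bibitem{GJ2015}
S.~Gao and S.~Jackson,
{\it Countable abelian group actions and hyperfinite equivalence relations},
Invent. Math., 201:309--383, 2015.

\bibitem{GMPS2008}
T.~Giordano, H.~Matui, I.~Putnam and C.~Skau,
{\it Orbit equivalence for Cantor minimal $\mZ^2$-systems},
J. Amer. Math. Soc., 21:863--892, 2008.

\bibitem{GMPS2010}
T.~Giordano, H.~Matui, I.~Putnam and C.~Skau,
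{\it Orbit equivalence for Cantor minimal $\mZ^d$-systems},
Invent. Math., 179:119--158, 2010.

\bibitem{GPS1995}
T.~Giordano, I.~Putnam and C.~Skau,
{\it Topological orbit equivalence and $C^*$-crossed products},
J. Reine Angew. Math., 469:51--111, 1995.

\bibitem{GPS2004}
T.~Giordano, I.~Putnam and C.~Skau,
{\it Affable equivalence relations and orbit structure of Cantor dynamical systems},
Ergodic Theory Dynam. Systems, 24:441--475, 2004.

\bibitem{HL2020}
S.~Hurder and O.~Lukina,
{\it Orbit equivalence and classification of weak solenoids},
Indiana Univ. Math. J., 69, 2020.

\bibitem{Kerr2020}
D.~Kerr,
{\it Dimension, comparison, and almost finiteness},
J. Eur. Math. Soc., 22:3697--3745, 2020.

\bibitem{Matui2008}
H.~Matui,
{\it An absorption theorem for minimal AF equivalence relations on Cantor sets},
J. Math. Soc. Japan, 60:1171--1185, 2008.

\bibitem{MR2023}
J.~Melleray and S.~Robert,
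{\it From invariant measures to orbit equivalence, via locally finite groups},
Ann. H. Lebesgue, 6, 2023; arXiv:2109.04701.

\bibitem{SS2024}
S.~Schneider and B.~Seward,
{\it Locally nilpotent groups and hyperfinite equivalence relations},
Math. Res. Lett., 31, 2024; arXiv:1308.5853.

\end{thebibliography}

\end{document}
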